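\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remarks}{Remarks}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\HH}{\mathbb H}
\newcommand{\KK}{\mathbb K}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\calB}{\mathcal B}
\newcommand{\calF}{\mathcal F}
\newcommand{\calR}{\mathcal R}
\newcommand{\calV}{\mathcal V}
\newcommand{\ov}{\overline}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\kabcd}{\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)}
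\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title[Linear independence of regularized inner products]{Linear independence of regularized inner products and irrational coefficients of Poincar\'e series}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a theorem of Ball--Rivoal type for the regularized Petersson inner product of Bringmann, Diamantis, and Ehlen. The normalized inner products of weakly holomorphic modular forms with rational Fourier coefficients span $\Q$-vector spaces whose dimensions grow at least like a power of the weight, or of the level. This holds in families which contain neither Eisenstein series nor forms with complex multiplication. As an application, we show unconditionally that Poincar\'e series for $\Gamma_0(4)$, and hence the associated harmonic Maass forms, have irrational Fourier coefficients in infinitely many weights. In every even weight $k\ge4$, the same is true for infinitely many groups $\Gamma_0(M)$ without CM forms.
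\end{abstract}

\maketitle

\section{Introduction and statement of results}

Little is known about the arithmetic nature of the Petersson inner product
\begin{equation}\label{pet}
\la f,g\ra=\int_{\Gamma\backslash\HH}f(\tau)\ov{g(\tau)}\,v^k\,\frac{du\,dv}{v^2}\qquad(\tau=u+iv)
\end{equation}
of two modular forms of weight $k$ with rational Fourier coefficients. If $f$ and $g$ have poles at the cusps, then the integral has to be regularized. Extending work of Duke, Imamo\=glu, and T\'oth \cite{DIT}, Bringmann, Diamantis, and Ehlen \cite{BDE} found a regularization for all weakly holomorphic forms. They proved that $\la f,g\ra$ is a finite linear combination of coefficients of the holomorphic part of a harmonic Maass form $G$ with $\xi_{2-k}(G)=g$. Questions about the values of \eqref{pet} are therefore also questions about the coefficients of mock modular forms.

These questions take a classical shape for Poincar\'e series. Let $k\ge4$ be even, let $m\in\Z\setminus\{0\}$, and put $q:=e^{2\pi i\tau}$. For $n\ge1$, the $n$-th coefficient of $\sum_{\gamma\in\Gamma_\infty\backslash\Gamma_0(M)}q^m|_k\gamma$ is
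\begin{equation}\label{kloo}
\delta_{m,n}+2\pi(-1)^{\frac k2}\left|\frac nm\right|^{\frac{k-1}2}\sum_{\substack{c\ge1\\ M\mid c}}\frac{S(m,n;c)}{c}\,\mathcal J_{k-1}\left(\frac{4\pi\sqrt{|m|n}}{c}\right).
\end{equation}
Here $S(m,n;c)$ is the Kloosterman sum, and $\mathcal J$ is the $J$-Bessel function if $m>0$ and the $I$-Bessel function if $m<0$. The numbers \eqref{kloo} are rational when there are no cusp forms. Bruinier, Ono, and Rhoades \cite{BOR} showed that complex multiplication (CM) gives further rational cases, such as $(k,M,m)=(4,9,-1)$. In general one expects transcendental numbers; see also \cite{On}.

Candelori \cite{Ca}, Brown \cite{Br1}, and Fonseca \cite{Fo} explained this expectation geometrically. In particular, Fonseca proved that the numbers \eqref{kloo} generate the field of single-valued periods of a modular motive, and he identified the inner product of \cite{BDE} with the hermitian form coming from its polarization. Transcendence is then predicted by Grothendieck's period conjecture. The unconditional methods of transcendence theory apply to periods of commutative algebraic groups. They reach CM forms, and the coefficients in weight $1/2$ studied by Bruinier and Ono \cite{BrO}. For cusp forms of weight $k\ge4$ without CM, we know of no earlier unconditional proof that even one of these single-valued periods is irrational.

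In this paper we prove that many of them are linearly independent. Let $N\in\N$ be odd, let $H$ be a subgroup of $(\Z/N\Z)^\times$ containing $-1$, and set
\[
\Gamma:=\left\{\kabcd\in\SL_2(\Z):\ b\equiv c\equiv0\ (\mathrm{mod}\ N),\ \ d\bmod N\in H\right\},\qquad
\mu:=[\SL_2(\Z):\Gamma],\qquad \delta:=\frac{\mu}{N^2}.
\]
Then $\delta=\prod_{p\mid N}(1+1/p)$ if $H=(\Z/N\Z)^\times$, whereas $\delta\ge N/4$ if $H=\{\pm1\}$. In all cases $\delta\ge1$. Let $\chi$ be the quadratic character of $\SL_2(\Z)$, that is, the character of $\eta^{12}$. For even $k$, write $M^!_k(\Gamma,\chi)$ for the space of weakly holomorphic modular forms of weight $k$ and character $\chi$ on $\Gamma$. For even $k\ge2$, define
\[
\calV_k(\Gamma):=\operatorname{span}_\Q\left\{(4\pi)^{k-1}\la f,g\ra:\ f,g\in M_k^!(\Gamma,\chi)\text{ have rational Fourier coefficients}\right\}.
\]
This space is finite-dimensional (see Section \ref{sec:hmf}). Our main result is the following.

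\begin{theorem}\label{thm:main}
There is an absolute constant $c>0$ such that, for every $\Gamma$ as above, every even $K\ge2$, and every $L$ with $0\le L\le K$, we have
\[
1+\dim_\Q\sum_{\substack{K\le k\le K+L\\ k\text{ even}}}\calV_k(\Gamma)\ \ge\ c\,\max\left\{\left(\frac{\delta}{K^2}\right)^{\frac13},\ \left(\frac{\delta L^3}{K^2}\right)^{\frac16}\right\}.
\]
\end{theorem}

Taking $N=1$ and $L=K$, or $H=\{\pm1\}$ and $L=0$, we obtain

\begin{corollary}\label{cor:main}
There is an absolute constant $c>0$ with the following properties.
\begin{enumerate}
\item For large $K$, the sum of the spaces $\calV_k(\SL_2(\Z))$ with $k\le K$ has dimension at least $cK^{1/6}$.
\item For each even $k\ge2$ and all large odd $N$, we have $\dim_\Q\calV_k(\pm\Gamma(N))\ge c\,(N/k^2)^{1/3}$.
\end{enumerate}
\end{corollary}

Under $f(\tau)\mapsto f(2\tau)$, the cusp forms in (1) make up the new subspaces of level $4$.

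Our second result concerns Poincar\'e series with trivial character. For a group $G$ between $\pm\Gamma_1(M)$ and $\Gamma_0(M)$, let $\KK_k(G)$ be the field generated by the Fourier coefficients of its Poincar\'e series of weight $k$ and all indices $m\neq0$. Thus $\KK_k(\Gamma_0(M))$ is generated by the numbers \eqref{kloo}. Put
\[
\Gamma^\flat:=\left\{\kabcd\in\Gamma_0(4N^2):\ d\bmod N\in H\right\}.
\]
In the next statement, degrees of fields may be infinite.

\begin{theorem}\label{thm:poincare}
For even $k\ge4$, we have $\calV_k(\Gamma)\subset\KK_k(\Gamma^\flat)$. Consequently, there are absolute constants $c,C>0$ such that the following hold.
\begin{enumerate}
\item For every large even $K$, there is an even $k\in[K,K+CK^{2/3}]$ for which one of the numbers \eqref{kloo} with $M=4$ is irrational. The compositum of the fields $\KK_k(\Gamma_0(4))$ with $k\le K$ has degree at least $cK^{1/6}$.
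\item For every even $k\ge4$, we have $[\KK_k(\Gamma^\flat):\Q]\ge c\,(\delta/k^2)^{1/3}$. In particular, one of the numbers \eqref{kloo} with $M=4N^2$ is irrational as soon as $\prod_{p\mid N}(1+1/p)\ge Ck^2$.
\end{enumerate}
\end{theorem}

\begin{remarks}\
\begin{enumerate}
\item These results do not come from CM forms. Suppose that all primes dividing $N$ are congruent to $1$ modulo $4$. This includes $N=1$, and it allows $\prod_{p\mid N}(1+1/p)$ to be arbitrarily large. A CM newform has level $|D|\,\mathrm N\mathfrak f$, where $D<0$ is a fundamental discriminant, and its character is $\left(\frac D\cdot\right)$ times a character modulo $\mathrm N\mathfrak f$. If the level divides $4N^2$, then $4\mid D$ and $\mathrm N\mathfrak f$ is odd, so the character has even conductor. Hence there is no CM form on $\Gamma^\flat$.
\item They do not come from Eisenstein series either, because forms in $M_k^!(\Gamma,\chi)$ have no constant term at any cusp. This is why we use $\chi$. For $\SL_2(\Z)$ with the trivial character, the Eisenstein series contribute odd zeta values, and a bound of the above size would say nothing about cusp forms.
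\item The results fall short of the conjectures. We do not prove transcendence, we do not single out one irrational coefficient, and we cannot prescribe the sign of $m$ in Theorem \ref{thm:poincare}. In particular, we do not settle the question in \cite{On} about the mock modular form with shadow $\Delta$.
\end{enumerate}
\end{remarks}

The regularized inner product is indefinite, but the proof rests on positivity. We consider a ring of real-analytic modular forms, contained in the ring studied in \cite{Br1}, whose integrals are linear forms in regularized inner products with controlled denominators. In this ring we find a modular function $\Phi\ne0$ of moderate height which is extremely small on all of $\HH$. The weighted integrals of $|\Phi|^2,|\Phi|^4,\dots$ converge and are positive. They decrease too quickly to lie in a $\Q$-vector space of small dimension. No zero estimate is needed.

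The model for Theorem \ref{thm:main} is the theorem of Ball and Rivoal \cite{BR} on odd zeta values. Fischler \cite{Fi} improved it by replacing explicit linear forms with forms obtained from Siegel's lemma. Auxiliary functions which are small on a domain, rather than vanishing at given points, were used systematically by Waldschmidt \cite{Wa}. Positivity of moments guarantees non-vanishing in the irrationality criteria of Zudilin \cite{Zu} and Brown \cite{Br2}. What we add is a real-analytic auxiliary function on a modular curve, and the use of its powers to bound a dimension.

Section \ref{sec:prelim} collects the facts about modular forms that we need. In Section \ref{sec:reg} we reduce real-analytic integrals to regularized inner products. Section \ref{sec:aux} contains the construction of $\Phi$, and Theorems \ref{thm:main} and \ref{thm:poincare} are proved in Section \ref{sec:proofs}.

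\section{Preliminaries}\label{sec:prelim}

Throughout, weakly holomorphic modular forms have even weight. We use the standard notation $E_2,E_4,E_6,\Delta,j$, and we set $D:=\frac1{2\pi i}\frac{\partial}{\partial\tau}$. The coefficient of $q^\nu$ in $f$ is denoted by $c_f(\nu)$.

\subsection{Weakly holomorphic modular forms and harmonic Maass forms}\label{sec:hmf}

Let $T:=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$. For $\gamma=\kabcd\in\SL_2(\Z)$, the off-diagonal entries of $\gamma T^t\gamma^{-1}$ are $ta^2$ and $-tc^2$. Hence every cusp of $\Gamma$ has width $N$, and there are $\mu/N$ cusps. Since $\chi(\gamma T^N\gamma^{-1})=(-1)^N=-1$, we have
\begin{equation}\label{halfint}
c_{f|\gamma}(\nu)=0\quad\text{unless}\quad\nu\in\tfrac1N\left(\tfrac12+\Z\right)\qquad\left(f\in M_k^!(\Gamma,\chi),\ \gamma\in\SL_2(\Z)\right).
\end{equation}
Put $\Gamma':=\Gamma\cap\Gamma(2)$, and let $S_k^!(\Gamma')\subset M_k^!(\Gamma')$ consist of the forms whose constant terms vanish at all cusps. The character $\chi$ is trivial on $\Gamma(2)$, so $M_k^!(\Gamma,\chi)\subset S_k^!(\Gamma')$. From now on we compute inner products on $\Gamma'$. This multiplies them by $6$ and does not change $\calV_k(\Gamma)$.

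We use two standard rationality statements. The first follows from \cite[Theorem 3.52]{Sh} after multiplication by a power of $\Delta$. For the second, see \cite[Section 6.2]{Sh}.
\begin{enumerate}
\item[(R1)] If $G$ is one of $\Gamma$, $\Gamma'$, $\pm\Gamma(N)$, $\pm\Gamma(2N)$, then $M_k^!(G)$ is spanned by forms with integral Fourier coefficients.
\item[(R2)] If $\phi\in M_0^!(\Gamma(N))$ has coefficients in $\Q(\zeta)$, where $\zeta:=e^{2\pi i/N}$, then so does $\phi|\gamma$ for every $\gamma\in\SL_2(\Z)$.
\end{enumerate}
We combine these with the following fact from linear algebra. If a series with coefficients in a subfield of $\C$ is a $\C$-linear combination of other such series, then it is a linear combination of them over that subfield.

Let $\calF_t$ be the standard fundamental domain of $\SL_2(\Z)$, truncated at height $t$. For a function $\Xi$ which is modular for $\Gamma'$, write $\Tr\Xi:=\sum_{\gamma\in\Gamma'\backslash\SL_2(\Z)}\Xi|\gamma$. Let $k\ge2$, let $f,g\in S_k^!(\Gamma')$, and put $\Xi=f\ov g\,v^{k-2}$. Inserting Fourier expansions, we find that for $t\ge1$
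\begin{equation}\label{trunc}
\int_{\calF_t}\Tr\Xi\;du\,dv=\mathrm{const}+\sum_{\substack{\nu\ne0\\ \nu\gg-\infty}}p_\nu(t)e^{-4\pi\nu t},
\end{equation}
with polynomials $p_\nu$ of bounded degree. The constant in \eqref{trunc} is the regularized inner product $\la f,g\ra$ of \cite[Section 3]{BDE}, applied to the vector-valued forms $(f|\gamma)_\gamma$ and $(g|\gamma)_\gamma$. Indeed, for $k\ge2$ the exponential integrals in that definition are elementary, and it amounts to removing the terms with $\nu<0$ and letting $t\to\infty$.

As in \cite{BDE}, harmonic Maass forms may have linear exponential growth at the cusps. The operator $\xi_{2-k}:=2iv^{2-k}\ov{\frac{\partial}{\partial\ov\tau}}$ maps those of weight $2-k$ onto $M_k^!(\Gamma')$; see \cite{BF} and \cite[Section 2]{BDE}. Theorems 3.2 and 4.1 of \cite{BDE} state that $\la\cdot,\cdot\ra$ is hermitian and that
\begin{equation}\label{BDE}
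\la f,\xi_{2-k}(G)\ra=\sum_{\gamma\in\Gamma'\backslash\SL_2(\Z)}\ \sum_\nu c_{f|\gamma}(-\nu)\,c^+_{G|\gamma}(\nu),
\end{equation}
where $c^+$ denotes a coefficient of the holomorphic part. Following Guerzhoy \cite{Gu}, for $f,h\in S_k^!(\Gamma')$ we consider the finite sum
\[
[f,h]:=\sum_{\gamma\in\Gamma'\backslash\SL_2(\Z)}\ \sum_{\nu\ne0}\frac{c_{f|\gamma}(-\nu)\,c_{h|\gamma}(\nu)}{\nu^{k-1}}.
\]

\begin{lemma}\label{lem:bol}
Let $k\ge2$.
\begin{enumerate}
\item If $f,g\in S_k^!(\Gamma')$ and $\xi_{2-k}(G)=g$, then $D^{k-1}G\in S_k^!(\Gamma')$ and $\la f,g\ra=[f,D^{k-1}G]$.
\item The space $D^{k-1}M^!_{2-k}(\Gamma')$ is orthogonal to $S_k^!(\Gamma')$ and has finite codimension in it. Each class in the quotient contains a form with poles only at the cusp $\infty$.
\item There are $h_1,\dots,h_s\in S_k^!(\Gamma')$ and signs $\epsilon_1,\dots,\epsilon_s$ such that
\[
\la f,g\ra=\sum_{\ell=1}^s\epsilon_\ell\,[f,h_\ell]\,\ov{[g,h_\ell]}\qquad\text{for all }f,g\in S_k^!(\Gamma').
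\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Since $g$ has no constant terms, each term of the non-holomorphic part of $G|\gamma$ is a power of $\ov q$ times a polynomial in $v$ of degree at most $k-2$. Such terms are annihilated by $D^{k-1}$. By Bol's identity, $D^{k-1}G$ is therefore a weakly holomorphic form of weight $k$, and $(D^{k-1}G)|\gamma$ has coefficients $\nu^{k-1}c^+_{G|\gamma}(\nu)$. Now use \eqref{BDE}.

(2) Let $\phi\in M^!_{2-k}(\Gamma')$ and $h\in S_k^!(\Gamma')$. Then $-[D^{k-1}\phi,h]$ is the constant term of $\Tr(\phi h)\in M_2^!(\SL_2(\Z))$, which is zero. With (1), this gives the orthogonality. By the Riemann--Roch theorem, the principal parts of $\phi$ can be prescribed freely at the cusps other than $\infty$, and at all cusps subject to finitely many linear conditions. The remaining claims follow, because $D^{k-1}$ acts bijectively on principal parts and $S_k(\Gamma')$ is finite-dimensional.

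(3) By (2), the hermitian form has finite rank. Choose an orthogonal basis $g_1,\dots,g_s$ modulo its radical with $\la g_\ell,g_\ell\ra=\epsilon_\ell=\pm1$. Then $\la f,g\ra=\sum_\ell\epsilon_\ell\la f,g_\ell\ra\ov{\la g,g_\ell\ra}$, and we apply (1) to each $g_\ell$.
\end{proof}

Part (2) and (R1) show that $\calV_k(\Gamma)$ is finite-dimensional.

\subsection{Some real-analytic modular forms}

A function has \emph{weight} $(\kappa,\kappa')$ if it transforms with the automorphy factor $(c\tau+d)^\kappa(c\ov\tau+d)^{\kappa'}$. Define
\[
Y:=4\pi v,\qquad A:=YE_2-12,\qquad B:=YE_2\ov{E_2}-12E_2-12\ov{E_2}.
\]
Then $YB-A\ov A=-144$. Since $E_2-12/Y$ is modular of weight $2$, the functions $Y,A,\ov A,B$ have weights $(-1,-1)$, $(1,-1)$, $(-1,1)$, $(1,1)$ for $\SL_2(\Z)$.

On functions of weight $(\kappa,\kappa')$, put $\vartheta:=12D-\kappa E_2$, and let $\ov\vartheta\Xi:=\ov{\vartheta\ov\Xi}$. These are commuting derivations which raise the weight by $(2,0)$ and $(0,2)$ and commute with the action of $\SL_2(\Z)$. The operator $\vartheta$ preserves weakly holomorphic forms and annihilates their complex conjugates. From $DY=-1$ and $12DE_2=E_2^2-E_4$ we get
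\begin{equation}\label{serre}
\vartheta Y=A,\qquad\vartheta A=-E_4Y,\qquad\vartheta\ov A=B,\qquad\vartheta B=-E_4\ov A.
\end{equation}

\begin{lemma}\label{lem:decomp}
Let $\alpha,\beta,\beta'\in\N_0$. Then $Y^\alpha A^\beta\ov A^{\beta'}$ is a finite sum of terms of the same weight of the form
\[
\phi\,\ov\psi\;\vartheta^\ell\,\ov\vartheta^{\ell'}(Y^w),\qquad\alpha\le w\le\alpha+\beta+\beta',
\]
where $\phi,\psi\in\Q[E_4,E_6]$ are modular forms.
\end{lemma}

\begin{proof}
Let $\mathsf Y,\mathsf A,\mathsf A',\mathsf B$ be indeterminates, with the weights of $Y,A,\ov A,B$. The derivations
\[
\mathsf e:=\mathsf A\partial_{\mathsf Y}+\mathsf B\partial_{\mathsf A'},\quad
\mathsf f:=\mathsf Y\partial_{\mathsf A}+\mathsf A'\partial_{\mathsf B},\qquad
\mathsf e':=\mathsf A'\partial_{\mathsf Y}+\mathsf B\partial_{\mathsf A},\quad
\mathsf f':=\mathsf Y\partial_{\mathsf A'}+\mathsf A\partial_{\mathsf B}
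\]
define the usual action of $\mathfrak{sl}_2\times\mathfrak{sl}_2$ on polynomials in the entries of a $2\times2$ matrix. By Cauchy's decomposition of this representation, the rational homogeneous polynomials of degree $d$ are spanned by
\[
(\mathsf{YB}-\mathsf{AA}')^{\frac{d-w}2}\,\mathsf e^\ell\,\mathsf e'^{\ell'}\mathsf Y^w\qquad(0\le\ell,\ell'\le w\le d,\quad w\equiv d\bmod2).
\]
This polynomial has weight $(2\ell-w,2\ell'-w)$. The two weights of $\mathsf Y^\alpha\mathsf A^\beta\mathsf A'^{\beta'}$ add up to $-2\alpha$, so only terms with $w=\alpha+\ell+\ell'\ge\alpha$ occur in its expansion.

Now substitute $Y,A,\ov A,B$ for the indeterminates. The determinant becomes $-144$. Let $Y_{w,\ell,\ell'}$ be the image of $\mathsf e^\ell\mathsf e'^{\ell'}\mathsf Y^w$. By \eqref{serre}, $\vartheta$ acts as $\mathsf e-E_4\mathsf f$, and hence
\[
Y_{w,\ell+1,\ell'}=\vartheta Y_{w,\ell,\ell'}+\ell(w-\ell+1)E_4\,Y_{w,\ell-1,\ell'}.
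\]
There is a conjugate recursion in $\ell'$. By induction, $Y_{w,\ell,\ell'}$ is a sum of terms of the required form.
\end{proof}

\section{Regularized integrals and inner products}\label{sec:reg}

Let $\calR$ be the span of the functions $g\ov h\,M$, where $g$ and $h$ are weakly holomorphic forms on $\Gamma$ with character $\chi$, and $M$ is a monomial in $Y,A,\ov A,B$. By \eqref{serre}, $\calR$ is stable under $\vartheta$ and $\ov\vartheta$. If $\Xi\in\calR$ has a fixed weight and $\gamma\in\SL_2(\Z)$, then $\Xi|\gamma$ has a unique expansion
\begin{equation}\label{expansion}
\sum_{\nu,\nu'\gg-\infty}\ \sum_{0\le e\ll1}c(\nu,\nu',e)\,q^\nu\,\ov q^{\nu'}\,Y^e.
\end{equation}
By \eqref{halfint}, no term has $\nu=0$. So if $\Xi$ has weight $(2,2)$, then its truncated integral again has the shape \eqref{trunc}. We define $I(\Xi)$ to be $4\pi$ times the constant there.

\begin{lemma}\label{lem:I}
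The linear functional $I$ has the following properties.
\begin{enumerate}
\item If $\Xi$ is integrable, then $I(\Xi)=4\pi\int_{\Gamma'\backslash\HH}\Xi\,du\,dv$.
\item For $k\ge2$ and $g,h\in M_k^!(\Gamma,\chi)$, we have $I(g\ov h\,Y^{k-2})=(4\pi)^{k-1}\la g,h\ra$.
\item If $\Psi\in\calR$ has weight $(0,2)$, then $I(\vartheta\Psi)=0$. If it has weight $(2,0)$, then $I(\ov\vartheta\Psi)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1), the left-hand side of \eqref{trunc} has a limit, so $p_\nu=0$ for $\nu<0$. Part (2) holds by definition. In (3), we have $\vartheta\Psi=12D\Psi$, and $\Tr\Psi\,d\ov\tau$ is invariant under $\SL_2(\Z)$. By Stokes' theorem, $\int_{\calF_t}\Tr(\vartheta\Psi)\,du\,dv$ is a constant multiple of $\int_0^1\Tr\Psi(u+it)\,du$. The latter is a sum of polynomials in $t$ times $e^{-4\pi\nu t}$ with $\nu\ne0$. The second case follows by conjugation.
\end{proof}

We next control sizes and denominators as the pole order grows. Let $d_x:=\operatorname{lcm}(1,2,\dots,x)$. By Chebyshev's estimate, $\log d_x=O(x)$.

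\begin{definition}
A sequence $(x_m)_{m\ge0}$ of rational numbers has \emph{type} $k$ if there is a $b\in\N$ such that, for all $m$,
\[
|x_m|\le b\,e^{8m}\qquad\text{and}\qquad b\,d_{2N(m+b)}^{\,k}\,x_m\in\Z.
\]
\end{definition}

\begin{lemma}\label{lem:type}
Let $k\ge2$, $\ell\in\N_0$, $g\in M^!_{k-2\ell}(\Gamma,\chi)$, and $h\in S_k^!(\Gamma')$. Then $m\mapsto[\vartheta^\ell(j^mg),h]$ is a finite $\C$-linear combination of sequences of type $k$.
\end{lemma}

\begin{proof}
We have $\vartheta^\ell(j^mg)|\gamma=\vartheta^\ell(j^m\cdot g|\gamma)$. Apply (R1) for $\pm\Gamma(2N)$ to the finitely many forms $g|\gamma$ and $h|\gamma$. It then suffices to show that
\[
x_m:=\sum_{\nu\ne0}c_{\vartheta^\ell(j^mg_0)}(-\nu)\,c_{h_0}(\nu)\,\nu^{1-k}
\]
has type $k$ whenever $g_0,h_0$ are weakly holomorphic forms on $\Gamma(2N)$ with integral coefficients. Only $\nu\in\frac1{2N}\Z$ with $-b\le\nu\le m+b$ contribute, where $b$ is independent of $m$. Since $(2N)^\ell\vartheta^\ell(j^mg_0)$ has integral coefficients, the claim on denominators follows.

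The coefficients of $j$ are positive, so $|j|\le j(i)=1728$ on the line $v=1$. By the Leibniz rule, $\vartheta^\ell(j^mg_0)=O((m+1)^\ell1728^m)$ on this line. The same bound then holds for its coefficients of index at most $b$. Moreover, $c_{h_0}(\nu)=O(e^{\varepsilon\nu})$ for every $\varepsilon>0$. As $1728<e^8$, we obtain $x_m=O(e^{8m})$.
\end{proof}

\begin{proposition}\label{prop:reduce}
Let $\Xi=g\ov h\,Y^\alpha A^\beta\ov A^{\beta'}\in\calR$ have weight $(2,2)$, where $g$ and $h$ have rational coefficients. Put $k_1:=\alpha+\beta+\beta'+2$. Then, for all $m,m'\in\N_0$,
\[
I\left(j^m\,\ov j^{m'}\,\Xi\right)\in\sum_{\substack{\alpha+2\le k\le k_1\\k\text{ even}}}\calV_k(\Gamma).
\]
Furthermore, there are finitely many $\theta_s\in\C$ and sequences $(x_{s,m})_m$, $(y_{s,m})_m$ of type $k_1$ such that
\begin{equation}\label{bilinear}
I\left(j^m\,\ov j^{m'}\,\Xi\right)=\sum_s\theta_s\,x_{s,m}\,y_{s,m'}\qquad\text{for all }m,m'\in\N_0.
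\end{equation}
\end{proposition}

\begin{proof}
By Lemma \ref{lem:decomp}, $\Xi$ is a finite sum of terms $g_1\ov{h_1}\,\vartheta^\ell\ov\vartheta^{\ell'}(Y^{k-2})$ of weight $(2,2)$ with $\alpha+2\le k\le k_1$. Here $g_1\in M^!_{k-2\ell}(\Gamma,\chi)$ and $h_1\in M^!_{k-2\ell'}(\Gamma,\chi)$ have rational coefficients; in particular, $k$ is even. Integrating by parts with Lemma \ref{lem:I}, we get
\[
I\left(j^mg_1\,\ov{j^{m'}h_1}\;\vartheta^\ell\ov\vartheta^{\ell'}(Y^{k-2})\right)=(-1)^{\ell+\ell'}(4\pi)^{k-1}\left\la\vartheta^\ell(j^mg_1),\,\vartheta^{\ell'}(j^{m'}h_1)\right\ra.
\]
The right-hand side lies in $\calV_k(\Gamma)$. It has the form \eqref{bilinear} by Lemma \ref{lem:bol}(3) and Lemma \ref{lem:type}.
\end{proof}

\section{A small real-analytic modular function}\label{sec:aux}

The module $M_0^!(\Gamma)$ has rank $\mu$ over $\C[j]$. By (R1), we may fix $\phi_1,\dots,\phi_\mu\in M_0^!(\Gamma)$ with integral coefficients which are linearly independent over $\C[j]$. Let $\omega:=E_4^2E_6/\Delta$, which has weight $2$, and define
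\[
X_1:=Y^2\,\omega\,\ov\omega,\qquad X_2:=YA\,\ov\omega,\qquad X_3:=Y\ov A\,\omega.
\]
These functions are invariant under $\SL_2(\Z)$. Fix $a\in\N$. For $n\in\N$, let $\calB_n$ be the family of $\Gamma$-invariant functions
\[
\phi_\iota\,\ov{\phi_{\iota'}}\;j^m\,\ov j^{m'}X_1^{e_1}X_2^{e_2}X_3^{e_3}\qquad(1\le\iota,\iota'\le\mu,\quad0\le m,m'<n,\quad0\le e_1,e_2,e_3<a).
\]
It has $|\calB_n|=\mu^2a^3n^2$ members and is stable under complex conjugation.

\begin{lemma}\label{lem:indep}
The family $\calB_n$ is linearly independent over $\C$.
\end{lemma}

\begin{proof}
Since expansions of the form \eqref{expansion} are unique, we may treat $q$, $\ov q$, and $Y$ as independent variables. The series $E_2,E_4,E_6$ are algebraically independent, and each $\phi_\iota$ is algebraic over $\C(j)$. Hence $Y,E_2,\ov{E_2}$ are algebraically independent over the field generated by $E_4$, $E_6$, the $\phi_\iota$, and their conjugates. The same is then true of $Y,A,\ov A$, and therefore of $X_1,X_2,X_3$. Finally, the series $\phi_\iota j^m$ are linearly independent, and so are the products $\phi_\iota j^m\cdot\ov{\phi_{\iota'}j^{m'}}$.
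\end{proof}

Now fix an even $K\ge2$, and put
\[
\Lambda:=a\left(\frac{\delta}{K^2}\right)^{\frac13},\qquad\lambda:=NKn.
\]
In the rest of the paper, the meaning of ``large $n$'' may depend on $\Gamma$, $K$, $a$, and all other fixed data, but \emph{implied constants are absolute}.

\begin{proposition}\label{prop:small}
There are absolute constants $c_1,C_1>0$ with the following property. Suppose that $\Lambda\ge C_1$ and that $n$ is large, and put $U:=c_1\Lambda\lambda$. Then there is a non-zero linear combination $\Phi$ of $\calB_n$, with integral coefficients of absolute value at most $e^\lambda$, such that
\begin{equation}\label{small}
|\Phi(\gamma\tau)|\le\min\left\{e^{-U},\,e^{U-3nv}\right\}\qquad\left(\gamma\in\SL_2(\Z),\ v\ge\tfrac{\sqrt3}2\right).
\end{equation}
In particular, $|\Phi|\le e^{-U}$ on $\HH$.
\end{proposition}

\begin{proof}
It suffices to prove \eqref{small} for $\gamma$ in a fixed set of representatives of $\Gamma\backslash\SL_2(\Z)/\la T\ra$, which has $\mu/N$ elements. Call a linear combination of $\calB_n$ \emph{admissible} if its coefficients are integers of absolute value at most $e^\lambda$.

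\smallskip
\emph{Step 1: The initial terms at the cusps.}
Let $\Phi$ be admissible. For large $n$, the function $\Phi|\gamma$ has an expansion \eqref{expansion} with
\[
\nu,\nu'\in\tfrac1N\Z,\qquad\nu,\nu'\ge-2n,\qquad0\le e<6a.
\]
On such expansions we use the submultiplicative norm
\[
\|\cdot\|:=\sum_{\nu,\nu',e}|c(\nu,\nu',e)|\,\exp\left(-\tfrac\pi2(\nu+\nu')\right).
\]
By (R1) and (R2), there is a $b\in\N$ such that each of the finitely many functions
\[
b\,\left(\phi_\iota\ov{\phi_{\iota'}}X_1^{e_1}X_2^{e_2}X_3^{e_3}\right)\big|\gamma
\]
can be written as $\sum_{p=0}^{N-1}\zeta^p\Psi_p$, where the $\Psi_p$ are expansions with integral coefficients and finite norm. Fix such decompositions. Multiplying by $j^m\ov j^{m'}$ and extending linearly, we obtain
\[
b\,\Phi|\gamma=\sum_{p=0}^{N-1}\zeta^p\,\Phi_{\gamma,p}.
\]
For large $n$, the $\Phi_{\gamma,p}$ have integral coefficients supported in the same range as above. Since $\|j\|=j(i/4)$ is an absolute constant and $n\le\lambda$, there is an absolute constant $C_0$ such that, for large $n$,
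\begin{equation}\label{norm}
\big\|\,\Phi|\gamma\,\big\|\le e^{C_0\lambda},\qquad\|\Phi_{\gamma,p}\|\le e^{C_0\lambda}.
\end{equation}
We shall choose $c_1C_1\ge C_0$, so that $e^{C_0\lambda}\le e^U$.

Let $\mathcal L(\Phi)$ be the list of all coefficients with $\nu+\nu'\le4n$ of all the $\Phi_{\gamma,p}$. It consists of
\[
O\left(\tfrac\mu N\cdot N\cdot(Nn)^2\cdot a\right)=O\left(\frac{|\calB_n|}{\delta a^2}\right)
\]
integers, each of size $e^{O(\lambda)}$ by \eqref{norm}. Since $\delta a^2\ge\Lambda^2$, the number of possible lists is
\begin{equation}\label{count1}
\exp\left(O\left(\Lambda^{-2}\,|\calB_n|\,\lambda\right)\right).
\end{equation}

\smallskip
\emph{Step 2: The remaining terms.}
Let $c(\nu,\nu',e)$ be the coefficients of $\Phi|\gamma$. For $\ell\in\frac1N\Z$, put
\[
\psi_\ell(z):=\sum c(\nu,\nu',e)\,e^{-2\pi(\nu+\nu')z}(4\pi z)^e,\qquad
\rho_\ell:=\sum|c(\nu,\nu',e)|\,\exp\left(-\tfrac\pi2(\nu+\nu')\right),
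\]
where both sums run over the indices with $\nu-\nu'=\ell$ and $\nu+\nu'>4n$. Then $\sum_\ell\rho_\ell\le e^U$. If $\mathcal L(\Phi)=0$, then
\begin{equation}\label{modes}
\Phi(\gamma\tau)=\sum_\ell\psi_\ell(v)\,e^{2\pi i\ell u}.
\end{equation}

For $s\in\N_0$, let $v_s:=\frac{\sqrt3}2\left(\frac54\right)^s$, and consider the disc $|z-v_s|\le v_s/2$. Let $\sigma:=\nu+\nu'>4n$. We have $(\pi-1)v_s-\frac\pi2\ge\frac{v_s}4$. For large $n$ we also have $(6\pi v_s)^{6a}\le e^{nv_s}$ for all $s$. Therefore, on the disc,
\[
\left|e^{-2\pi\sigma z}(4\pi z)^e\right|\le e^{-\pi\sigma v_s}(6\pi v_s)^{6a}\le e^{-\frac{\pi\sigma}2}e^{-\sigma v_s}.
\]
Because $\nu,\nu'\ge-2n$, we have $|\ell|\le\sigma+4n\le2\sigma$. It follows that
\begin{equation}\label{disc}
|\psi_\ell(z)|\le\rho_\ell\,\exp\left(-\max\left\{4n,\tfrac{|\ell|}2\right\}v_s\right)\qquad\left(|z-v_s|\le\tfrac{v_s}2\right).
\end{equation}

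Call $(\ell,s)$ \emph{relevant} if $\max\{1,|\ell|/2\}\,v_s\le3U$. For each $s$ there are at most $15NU/v_s$ relevant pairs, so there are $O(NU)$ in total. For a relevant pair, write
\[
\psi_\ell(z)=\sum_{t\ge0}\alpha_t\left(\frac{2(z-v_s)}{v_s}\right)^t.
\]
The numbers $\alpha_t=\alpha_t(\Phi;\gamma,\ell,s)$ depend linearly on $\Phi$, and $|\alpha_t|\le\rho_\ell\le e^U$ by Cauchy's estimate. Divide the disc of radius $e^U$ into $e^{O(U)}$ cells of diameter at most $e^{-2U}$. Let $\mathcal M(\Phi)$ record the cell containing $\alpha_t$, for every $\gamma$, every relevant pair, and every $t\le5U$. This involves $O(\frac\mu N\cdot NU\cdot U)$ numbers. By the definitions of $\Lambda$ and $\lambda$, we have $\mu U^3=c_1^3|\calB_n|\lambda$. Hence the number of possible records is
\begin{equation}\label{count2}
\exp\left(O\left(\mu U^3\right)\right)=\exp\left(O\left(c_1^3\,|\calB_n|\,\lambda\right)\right).
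\end{equation}

\smallskip
\emph{Step 3: The box principle.}
Choose first $c_1$ small and then $C_1\ge C_0/c_1$ large, so that the product of \eqref{count1} and \eqref{count2} is less than $\exp(|\calB_n|\lambda)$. At least $\exp(|\calB_n|\lambda)$ admissible combinations have non-negative coefficients. Two of them therefore have the same $\mathcal L$ and the same $\mathcal M$. Their difference $\Phi$ is admissible, and it is non-zero by Lemma \ref{lem:indep}. It satisfies $\mathcal L(\Phi)=0$, and $|\alpha_t|\le e^{-2U}$ for all relevant pairs and all $t\le5U$.

Let $v_s\le v\le v_{s+1}$, so that $0\le2(v-v_s)/v_s\le\frac12$. Since $4v_s\ge3v$, equations \eqref{modes} and \eqref{disc} give $|\Phi(\gamma\tau)|\le e^{U-3nv}$. If $(\ell,s)$ is not relevant, then $|\psi_\ell(v)|\le\rho_\ell e^{-3U}$ by \eqref{disc}. If it is relevant, then
\[
|\psi_\ell(v)|\le2e^{-2U}+2\rho_\ell\,2^{-5U}\le2e^{-2U}+2\rho_\ell\,e^{-3U}.
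\]
Summing over $\ell$ yields $|\Phi(\gamma\tau)|=O(NUe^{-2U})$, which is at most $e^{-U}$ for large $n$.
\end{proof}

\section{Linear independence and applications}\label{sec:proofs}

\subsection{Linear independence}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\calV$ be the sum of the spaces $\calV_k(\Gamma)$ with $K\le k\le K+L$, and put
\[
r:=1+\dim_\Q\calV,\qquad a:=1+\left\lfloor\frac L{24r}\right\rfloor.
\]
We claim that
\begin{equation}\label{claim}
\Lambda=a\left(\frac\delta{K^2}\right)^{\frac13}=O(r).
\end{equation}
Since $a\ge1$ and $a\ge L/(24r)$, this gives $\delta/K^2=O(r^3)$ and $\delta L^3/K^2=O(r^6)$, which is the theorem.

To prove \eqref{claim}, we may assume that $\Lambda\ge C_1$. Let $n$ be large, and let $\Phi$ be as in Proposition \ref{prop:small}. The form
\[
f_0:=\eta^{12}\,\omega^{\frac{K+6}2}\Delta^{-1}\in M_K^!(\Gamma,\chi)
\]
has integral coefficients. Define
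\[
J_t:=I\left(|f_0|^2\,Y^{K-2}\,|\Phi|^{2t}\right)\qquad(1\le t\le2r).
\]
The pole order of $f_0$ does not depend on $n$. So the integrands decay exponentially at all cusps, by \eqref{small}. They are non-negative, real-analytic, and not identically zero. By Lemma \ref{lem:I}(1) and \eqref{small}, we get
\begin{equation}\label{chain}
J_t>0\quad(1\le t\le2r),\qquad J_{t+1}\le e^{-2U}J_t\quad(1\le t<2r).
\end{equation}

We next determine the arithmetic shape of $J_t$. The function $|\Phi|^{2t}$ is an integral linear combination of products of $2t\le4r$ members of $\calB_n$. For large $n$, the absolute values of the coefficients add up to at most $(|\calB_n|e^\lambda)^{4r}\le e^{5r\lambda}$. After multiplication by $|f_0|^2Y^{K-2}$, each product has the form $j^m\ov j^{m'}\Xi$ with $m,m'\le4rn$. Here $\Xi$ is as in Proposition \ref{prop:reduce} and lies in a finite set which is \emph{independent of $n$}. Its exponents satisfy
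\[
\alpha+2\ge K,\qquad\alpha+\beta+\beta'+2\le K+24r(a-1)\le K+L\le2K.
\]
Thus $J_t\in\calV$, by Proposition \ref{prop:reduce}.

Choose $\Q$-linear maps $\pi_1,\dots,\pi_{r-1}\colon\C\to\Q$ whose restrictions to $\calV$ form a system of coordinates. Applying $\pi_\ell$ to \eqref{bilinear} replaces each of the finitely many $\theta_s$ by a fixed rational number. All sequences which occur have type $2K$. Hence there is a $b\in\N$, independent of $n$, such that the numbers
\[
Z_{\ell,t}:=b\;d_{2N(4rn+b)}^{\,4K}\;\pi_\ell(J_t)\qquad(1\le\ell<r,\quad1\le t\le2r)
\]
are integers, and such that $|\pi_\ell(J_t)|\le b\,e^{64rn+5r\lambda}$. Recall that $\lambda=NKn$. By Chebyshev's estimate, there is an absolute constant $C_2$ such that $|Z_{\ell,t}|\le e^{C_2r\lambda}$ for large $n$.

The system $\sum_tZ_{\ell,t}z_t=0$ has fewer than $r$ equations in $2r$ unknowns. By Siegel's lemma, it has a non-zero integral solution with $|z_t|\le2re^{C_2r\lambda}$. Since the $J_t$ lie in $\calV$, this solution satisfies $\sum_tz_tJ_t=0$. Let $t_0$ be minimal with $z_{t_0}\ne0$. Then \eqref{chain} gives
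\[
0<J_{t_0}\le\sum_{t>t_0}|z_t|J_t\le4r^2e^{C_2r\lambda-2U}J_{t_0}.
\]
Therefore $2c_1\Lambda\lambda\le C_2r\lambda+\log(4r^2)$. Letting $n\to\infty$, we obtain $2c_1\Lambda\le C_2r$, which proves \eqref{claim}.
\end{proof}

\subsection{Application: Poincar\'e series}

Let $k\ge4$ be even. For $\nu\in\frac1{2N}\Z\setminus\{0\}$, put
\[
\varphi_\nu(\tau):=\frac{q^{-\nu}}{(k-2)!}\int_0^{4\pi\nu v}t^{k-2}e^{-t}\,dt=q^{-\nu}-\ov q^{\,\nu}\sum_{\ell=0}^{k-2}\frac{(4\pi\nu v)^\ell}{\ell!},
\]
and define
\[
P_\nu:=\sum_{\gamma\in\Gamma'_\infty\backslash\Gamma'}q^\nu\big|_k\gamma,\qquad F_\nu:=\sum_{\gamma\in\Gamma'_\infty\backslash\Gamma'}\varphi_\nu\big|_{2-k}\gamma.
\]
Since $\varphi_\nu$ vanishes to order $k-1$ as $v\to0$, both series are dominated by $\sum|c\tau+d|^{-k}$, and $F_\nu$ is a harmonic Maass form of weight $2-k$. The form $P_\nu$ vanishes at the cusps other than $\infty$, and $P_\nu-q^\nu$ vanishes at $\infty$. In particular, $P_\nu\in S_k^!(\Gamma')$. Differentiating termwise, we find
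\begin{equation}\label{lifts}
\xi_{2-k}(F_\nu)=\frac{(4\pi\nu)^{k-1}}{(k-2)!}\,P_\nu,\qquad D^{k-1}F_\nu=-\nu^{k-1}P_{-\nu}.
\end{equation}
For $\nu>0$, these are the harmonic lifts of Bringmann and Ono \cite{BO}. The argument below for the inclusion in Theorem \ref{thm:poincare} follows the approach of Fonseca \cite{Fo} for $\Gamma_0(M)$.

\begin{proof}[Proof of Theorem \ref{thm:poincare}]
The substitution $\tau\mapsto2N\tau$ turns $P_\nu$ into the Poincar\'e series of index $2N\nu$ for $\Gamma^\flat$. So $\KK:=\KK_k(\Gamma^\flat)$ is generated by the coefficients of the $P_\nu$. These are real, because the reflection $\tau\mapsto-\ov\tau$ normalizes $\Gamma'$.

By \eqref{lifts} and Lemma \ref{lem:bol}(1),
\[
(4\pi)^{k-1}\la P_{\nu'},P_\nu\ra=-(k-2)!\,[P_{\nu'},P_{-\nu}].
\]
Only the $2N$ cosets belonging to the cusp $\infty$ contribute to the right-hand side, and they contribute equally. Therefore
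\begin{equation}\label{inK}
(4\pi)^{k-1}\la P_{\nu'},P_\nu\ra=-2N\,(k-2)!\sum_{\ell\in\frac1{2N}\Z\setminus\{0\}}\frac{c_{P_{\nu'}}(-\ell)\,c_{P_{-\nu}}(\ell)}{\ell^{k-1}}\in\KK,
\end{equation}
the sum being finite.

The $P_\nu$ with $\nu>0$ span $S_k(\Gamma')$, and those with $\nu<0$ realize all principal parts at $\infty$. By Lemma \ref{lem:bol}(2) and (R1), the space $S_k^!(\Gamma')$ is spanned by the $P_\nu$ together with the forms $D^{k-1}\phi$, where $\phi\in M^!_{2-k}(\Gamma')$ has integral coefficients. All of these have coefficients in $\KK$. Hence every form in $M_k^!(\Gamma,\chi)$ with rational coefficients is a $\KK$-linear combination of them. The forms $D^{k-1}\phi$ do not contribute to inner products, so \eqref{inK} gives $\calV_k(\Gamma)\subset\KK$.

For (1), take $N=1$, so that $\Gamma^\flat=\Gamma_0(4)$. Apply Theorem \ref{thm:main} with $L=CK^{2/3}$, where $C$ is a large absolute constant and $K\ge C^3$. The sum of the spaces $\calV_k(\Gamma)$ with $K\le k\le K+L$ then has dimension at least $2$, so one of them is not contained in $\Q$. The bound on the degree follows from Theorem \ref{thm:main} for the weights between $K'$ and $2K'$, where $K':=2\lfloor K/4\rfloor$.

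For (2), apply Theorem \ref{thm:main} with $K=k$ and $L=0$, and note that $2[\KK:\Q]\ge1+\dim_\Q\calV_k(\Gamma)$.
\end{proof}

By \eqref{lifts}, the non-constant coefficients of the holomorphic part of $F_\nu$ are non-zero rational multiples of those of $P_{-\nu}$. Thus, whenever Theorem \ref{thm:poincare} gives $\KK_k(\Gamma^\flat)\ne\Q$, one of the mock modular forms $F_\nu^+$ has an irrational coefficient. Its shadow is a cusp form if $\nu>0$ and is weakly holomorphic if $\nu<0$.

\end{document}
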